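\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\TV}{TV}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Entropy wakes for the 1D Euler equations]{Entropy wakes for the 1D compressible Euler equations: An application to the failure of the Glimm--Lax estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stability in the supremum norm of a gas at rest governed by the one-dimensional non-isentropic Euler equations. For genuinely nonlinear systems of two conservation laws, Glimm and Lax showed that data of small oscillation produce solutions of small oscillation, however large their total variation is. We prove that this is false for the three equations of gas dynamics. There are smooth, compactly supported, isentropic perturbations, arbitrarily small in any given $C^r$ norm, whose solutions develop a permanent rise in temperature of a size independent of the perturbation. The pressure and the velocity remain small. The proof rests on the \textit{entropy wake} of a sound pulse, an inviscid counterpart of Koike's inter-diffusion wave. A pulse of amplitude $\eps$ leaves a wake of size $\eps^3$ with a definite sign, and we superpose on the order of $\eps^{-3}$ such wakes on one piece of the gas.
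\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Sound waves in an inviscid gas steepen into shocks, and a shock heats the fluid that it crosses. The heating is of third order in the amplitude, so it is usually neglected for weak waves. In this paper we show that it makes the rest state unstable in the supremum norm.

For genuinely nonlinear systems of two equations, such as isentropic gas dynamics, constant states are stable in this norm by the theorem of Glimm and Lax~\cite{GL70}. No restriction on the total variation is needed there. Whether the full Euler system has the same property has, to our knowledge, remained open. We answer this question in the negative, for every equation of state satisfying the usual convexity conditions.

The idea comes from Koike's work~\cite{Koike} on a point mass in a viscous barotropic fluid. The main sound waves are exponentially small at the position of the mass. What remains there is a secondary wave, called an \textit{inter-diffusion wave}, which a sound wave generates in a characteristic family of different speed. To leading order it is driven by the dissipation rate of the sound wave. This source has a sign, which turns an upper bound into a lower bound~\cite[Lemma~3.2 and Corollary~2.1]{Koike}. We isolate the corresponding wave for the Euler equations, where the dissipation sits on shocks and the receiving family is the entropy. This family neither moves nor decays, so the contributions of successive sound pulses add up.

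Below we introduce the equations and describe the problem and its history. Section~\ref{sec:main} contains the main theorem and two corollaries, and Section~\ref{sec:proofs} contains their proofs.

\subsection{Model equations}
Let $v$ be the specific volume, $u$ the velocity, and $s$ the specific entropy of a gas. Let $e=e(v,s)$ be its internal energy, so that the pressure is $p=-e_v$ and the temperature is $\theta=e_s$. In the Lagrangian mass coordinate the Euler equations read
\begin{equation}\label{eq:Euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Bigl(e+\frac{u^2}{2}\Bigr)_t+(pu)_x=0 .
\end{equation}
We assume that $e$ is smooth and that, at a reference state,
\begin{equation}\label{eq:EOS}
\theta>0,\qquad D^2e \text{ is positive definite},\qquad e_{vvv}\neq 0 .
\end{equation}
These conditions hold at every state of an ideal polytropic gas with $\gamma>1$.

Our argument uses little of the form of~\eqref{eq:Euler}. We therefore consider a system
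\begin{equation}\label{eq:CL}
U_t+f(U)_x=0,\qquad U(x,0)=U_0(x),\qquad x\in\R,\ t>0,
\end{equation}
of $n\geq2$ equations, where $f$ is smooth near a state $\bar U\in\R^n$ and satisfies the following two hypotheses.
\begin{enumerate}[label=(H\arabic*)]
\item There is a smooth function $s=s(U)$ such that $\nabla s\neq0$, the Hessian $D^2s$ is negative definite, and $\nabla s\,Df\equiv0$.
\item The eigenvalues $\lambda_1<\dots<\lambda_n$ of $Df$ are real and distinct, and the nonzero ones are genuinely nonlinear.
\end{enumerate}
For~\eqref{eq:Euler} we take $U=(v,u,e+u^2/2)$ and $f=(-u,p,pu)$. Then (H1) expresses the concavity of the entropy and the identity $s_t=0$ for smooth flows. The eigenvalues are $0$ and $\pm\sqrt{e_{vv}}$, and (H2) follows from~\eqref{eq:EOS}.

By (H1), one eigenvalue $\lambda_{i_0}$ vanishes identically. We call the other families \textit{acoustic}. Replacing $x$ by $-x$ if necessary, we assume that $\lambda_n>0$. We write $\bar s=s(\bar U)$ and $\bar\lambda_i=\lambda_i(\bar U)$.

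\subsection{Stability in the supremum norm}
We ask whether there is a function $\omega$ with $\omega(0_+)=0$ such that
\begin{equation}\label{eq:GL}
\sup_{t\geq0}\|U(t)-\bar U\|_{L^\infty}\leq\omega\bigl(\|U_0-\bar U\|_{L^\infty}\bigr),
\end{equation}
independently of the total variation $\TV U_0$. An estimate of this kind is the basis of the theory of Glimm and Lax~\cite{GL70} for bounded and periodic data; see also Bianchini, Colombo, and Monti~\cite{BCM10}.

For more than two equations, the positive results all involve the variation. Glimm's existence theorem~\cite{Glimm65} and Young's estimate of the supremum norm~\cite{Young93} require it to be small. For~\eqref{eq:Euler}, Temple and Young~\cite{TY96} allow large variation on any finite time interval, provided that the amplitude is small in terms of the variation and the time. Qu and Xin~\cite{QX15} prove long-time existence for small periodic data.

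The negative results concern other systems. Joly, M\'etivier, and Rauch~\cite{JMR94} found $3\times3$ systems in which resonance amplifies small solutions by arbitrarily large factors. Their solutions remain small, and their systems have no strictly convex entropy. Blow-up for specially designed systems was found by Young~\cite{Young99} and Jenssen~\cite{Jenssen00}. The works closest to ours are those of Bourdarias, Gisclon, and Junca~\cite{BGJ10} on a model of gas adsorption, and of Bourdarias, Choudhury, Guelmame, and Junca~\cite{BCGJ22} on triangular systems. They obtain blow-up of a linearly degenerate variable by accumulating the cubic jumps that it undergoes across shocks. That mechanism is also ours. In their systems, however, the shocks are governed by a scalar equation that is decoupled from the growing variable.

There is no such decoupling in~\eqref{eq:Euler}, and this is the main difficulty. The heated gas reflects the later pulses. A pulse of amplitude $\eps$ crossing entropy variations of fixed size causes interactions of order $\eps$, far larger than the gain $\eps^3$ that we want to detect. Moreover, about $\eps^{-3}$ pulses are needed, so the data have variation of order $\eps^{-2}$. We deal with the first point by showing that the variation of the entropy alone grows by only $O(\eps^3)$ per pulse. We deal with the second by placing the pulses so far apart that each has decayed before the next one meets it.

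\section{Main theorem}\label{sec:main}
Before stating the results, we specify the class of solutions and define the entropy wake.

\subsection{Admissible solutions and entropy wakes}
An \textit{entropy solution} of~\eqref{eq:CL} is a weak solution, continuous in time with values in $L^1_{\rm loc}$, such that $s(U)_t\geq0$. We recall the standard theory for small variation~\cite[Chapters~7--9]{Bressan}. There are constants $\delta_0,L,\Lambda>0$ and a semigroup $S_t$ of entropy solutions whose domain contains every $V\in\bar U+L^1$ with $\TV V\leq\delta_0$. It satisfies
\begin{equation}\label{eq:Lip}
\|S_tV-S_tV'\|_{L^1}\leq L\|V-V'\|_{L^1}.
\end{equation}
If $V=V'$ on $(a,b)$, then $S_tV=S_tV'$ on $(a+\Lambda t,b-\Lambda t)$. For piecewise constant $V$, the solution consists of Lax's Riemann fans until these meet. The trajectories are the limits of front tracking and of Glimm's scheme~\cite{Bressan95}, and they are the only entropy solutions with values in the domain of the semigroup~\cite{BDL23}.

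Our data have large variation, so we localize this notion. An entropy solution is \textit{admissible} if, for every point $(y,\tau)$, it coincides with some trajectory $S_{t-\tau}V$ on some triangle
\[
\{(x,t): t\geq\tau,\ |x-y|<r-\Lambda(t-\tau)\},\qquad r>0.
\]
Admissible solutions are determined by their data. Indeed, if two of them agree at one time on a section of a backward cone with slopes $\pm\Lambda$, then they agree in the cone slightly later, by finite propagation speed and compactness. The set of times of agreement is also closed.

Let $r_i$ be right eigenvectors of $Df$. Since $\nabla s$ is a left eigenvector for the simple eigenvalue $0$, we can normalize them so that
\[
\nabla s\cdot r_{i_0}=1;\qquad \nabla s\cdot r_i=0,\quad \nabla\lambda_i\cdot r_i=1\quad(i\neq i_0).
\]
Let $\sigma\mapsto\Psi_i(\sigma)U$ be the Lax curve of right states issuing from the left state $U$. We call $\sigma$ the \textit{strength} of the wave. For contacts ($i=i_0$) and rarefactions ($i\neq i_0$, $\sigma\geq0$), the curve is the flow of $r_i$. For shocks ($i\neq i_0$, $\sigma<0$), it is the Hugoniot curve, parametrized to have second-order contact with this flow.

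Across a contact, $f$ is constant and $s$ jumps by exactly $\sigma$. Across an acoustic wave, Lemma~\ref{lem:cubic} gives
\begin{equation}\label{eq:wake}
F_i(\sigma,U)\coloneqq s(\Psi_i(\sigma)U)-s(U)=\min(\sigma,0)^3g_i(\sigma,U),\qquad \lambda_ig_i>0,
\end{equation}
with $g_i$ smooth. Thus a shock of either direction raises the entropy of the particles behind it, and a rarefaction leaves it unchanged. We call the resulting stationary profile the \textit{entropy wake} of the wave.

\subsection{Accumulation of entropy wakes}
Let $R(\sigma)=\Psi_n(\sigma)\bar U$ for small $\sigma\geq0$. A \textit{pulse} is a compactly supported function $\chi\colon\R\to[0,1]$ with $\TV\chi=2$ and maximum $1$. Our data have the form $R(\eps\varphi)$, where $\varphi$ is a sum of pulses. They are right-moving simple waves, and $s\equiv\bar s$ initially.

\begin{thm}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. There exist $\eps_0,\eta,c,C>0$ with the following property. Let $0<\eps\leq\eps_0$, and let $N$ be an integer with $1\leq N\leq\eta\eps^{-3}$. Then there are a time $T>0$ and a sum $\varphi$ of $N$ smooth pulses with disjoint supports such that~\eqref{eq:CL} with $U_0=R(\eps\varphi)$ has a global admissible solution $U$. This solution satisfies
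\begin{equation}\label{eq:main1}
\sup_{t\geq0}\|f(U(t))-f(\bar U)\|_{L^\infty}\leq C\eps,\qquad \lim_{t\to\infty}\TV f(U(t))=0,
\end{equation}
and
\begin{equation}\label{eq:main2}
cN\eps^3\leq\int_0^1\bigl(s(U(x,t))-\bar s\bigr)\,dx\leq\|s(U(t))-\bar s\|_{L^\infty}\leq CN\eps^3\qquad(t\geq T).
\end{equation}
\end{thm}

Taking $N$ as large as allowed, we find that~\eqref{eq:GL} fails even for very smooth data. For $q\geq1$, let
\[
|V|_q=\sup\Bigl(\sum_l|V(x_{l+1})-V(x_l)|^q\Bigr)^{1/q}
\]
be the $q$-variation, where the supremum is over finite increasing sequences $(x_l)$.

\begin{cor}\label{cor:instability}
Assume \textup{(H1)} and \textup{(H2)}. There is $\eta_0>0$ such that, for every $\zeta>0$, $r\in\mathbb N$, and $q>3$, some datum $U_0\in\bar U+C_c^\infty$ with
\[
\|U_0-\bar U\|_{C^r}+|U_0|_q\leq\zeta
\]
has a global admissible solution with $\|U(t)-\bar U\|_{L^\infty}\geq\eta_0$ for all large $t$.

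For the Euler equations~\eqref{eq:Euler} under~\eqref{eq:EOS}, the pressure and the velocity stay within $\zeta$ of their reference values. The temperature exceeds its reference value by at least $\eta_0$, for all large times, on a fixed set of particles of positive mass.
\end{cor}

If the derivatives are not required to be small, the growth can be made to occur arbitrarily fast, and for periodic data.

\begin{cor}\label{cor:periodic}
Let $T_*=1/(4\Lambda)$. For every $\zeta>0$ and $t_*\in(0,T_*)$, there is a smooth $1$-periodic datum with $\|U_0-\bar U\|_{L^\infty}\leq\zeta$ whose admissible solution exists on $[0,T_*]$ and satisfies
\[
\|U(t)-\bar U\|_{L^\infty}\geq\eta_0\qquad(t_*\leq t\leq T_*).
\]
\end{cor}

We add some comments before turning to the proofs.

\begin{rem}
The data in Theorem~\ref{thm:main} have variation $\mathcal V\asymp N\eps$. The final deviation from $\bar U$ is therefore of exact order $\eps^2\mathcal V$. It overtakes the initial amplitude when $\mathcal V\gg\eps^{-1}$ and reaches a fixed size when $\mathcal V\asymp\eps^{-2}$. This is consistent with~\cite{Young93,TY96}, where $\mathcal V$ is small or is fixed before $\eps$. Corollary~\ref{cor:instability} also excludes any version of~\eqref{eq:GL} in which the right-hand side involves the $q$-variation with $q>3$. The same exponent $3$ appears in~\cite{BCGJ22}.
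\end{rem}

\begin{rem}
In~\cite{Koike}, the two inter-diffusion waves enter the velocity of the point mass with opposite signs and can cancel. By~\eqref{eq:wake}, entropy wakes cannot. For the lower bound in~\eqref{eq:main2} we may thus follow one shock per pulse and discard all the others.
\end{rem}

\begin{rem}
The change to Eulerian coordinates preserves entropy solutions away from vacuum~\cite{Wagner87} and does not alter the values taken by the state. The instability in the supremum norm therefore holds in those coordinates as well.
\end{rem}

\begin{rem}
We prove growth to a fixed size $\eta_0$, not unbounded growth. The construction stops when the variation of the entropy reaches the limit of Glimm's theory. In particular, we do not decide whether all small bounded or periodic data have global solutions. Nor do we treat the viscous heat-conducting gas. For that system the temperature is bounded in terms of the $H^1$ norm of the data and the initial lower bounds of $v$ and $\theta$~\cite{LL16}, and we do not know whether the analogue of~\eqref{eq:GL} holds.
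\end{rem}

\section{Proofs}\label{sec:proofs}
Sections~\ref{sec:ft}--\ref{sec:lower} give upper and lower bounds for the wake of one pulse. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proofmain}, and its corollaries in Section~\ref{sec:proofcor}.

All states lie in a small ball around $\bar U$. We shrink this ball and $\delta_0$ finitely many times. Unless stated otherwise, $C$ denotes constants depending only on $f$, $s$, and $\bar U$.

\subsection{Front tracking and decay of acoustic waves}\label{sec:ft}
Let $V-\bar U$ have compact support, with $\TV V\leq\delta_0$. We approximate $V$ in $L^1$ by step functions obtained by sampling its one-sided limits. This increases none of the variations of $V$, $f(V)$, and $s(V)$. The front tracking algorithm~\cite[Chapters~7 and~8]{Bressan}, applied with the parametrization fixed above, produces piecewise constant functions $U^h$, $h>0$, with the following properties.
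\begin{enumerate}[label=(F\arabic*)]
\item There are finitely many fronts. They meet two at a time, and their speeds are less than $\Lambda$ in modulus. Moreover, $\TV U^h(t)\leq C\TV V$.
\item A \textit{physical} front of family $i$ and strength $\sigma$ joins a left state $U$ to $\Psi_i(\sigma)U$. Contacts are at rest. Shocks and rarefaction fronts have the Rankine--Hugoniot and the characteristic speed, respectively, up to an error $h$. The jumps across the remaining, \textit{non-physical}, fronts add up to at most $h$ at each time.
\item Initial jumps are resolved by Lax's solution, with rarefactions split into small fronts. When two physical fronts meet, either Lax's solution is used again, or a simplified solver is used. In the latter case the fronts continue with unchanged strengths, added if the families agree, and a non-physical front carries the error. A physical front keeps its strength when it crosses a non-physical one.
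\item As $h\to0$, $U^h(t)\to S_tV$ in $L^1_{\rm loc}$ for every $t$.
\end{enumerate}
The small changes of speed that prevent multiple interactions are made on fronts other than contacts.

When fronts of families $i,j$ and strengths $\alpha,\beta$ meet, the outgoing strengths $\sigma_k^+$ obey Glimm's estimate
\begin{equation}\label{eq:Glimm}
\sum_{k=1}^n\bigl|\sigma_k^+-\alpha\mathbf 1_{k=i}-\beta\mathbf 1_{k=j}\bigr|\leq C|\alpha\beta| .
\end{equation}

We also use the qualitative part of Liu's description of the long-time behavior of Glimm solutions.

\begin{thm}[Liu~\cite{Liu77a,Liu77b}]\label{thm:Liu}
Consider a strictly hyperbolic system whose fields are genuinely nonlinear or linearly degenerate. Suppose that the datum has sufficiently small total variation and equals the same constant on both sides outside a bounded interval. Then the total strength of the waves of each genuinely nonlinear family in the solution tends to zero as $t\to\infty$.
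\end{thm}

Since $f$ is constant across contacts, it follows for our $V$ that
\begin{equation}\label{eq:decay}
\lim_{t\to\infty}\TV f(S_tV)=0 .
\end{equation}

\subsection{Structure of wave interactions}
Let $A(t)$ be the sum of $|\sigma|$ over the acoustic fronts of $U^h(t)$, and let $E(t)$ be the same sum over the contacts. By~\eqref{eq:Glimm}, an interaction changes $E$ by $O(|\alpha\beta|)$. This is too crude for us, and we need the following refinement. Estimates of this type are familiar in gas dynamics; compare~\cite{TY96}.

\begin{lem}\label{lem:interaction}
Suppose that two physical fronts of strengths $\alpha$ and $\beta$ meet. If both are acoustic, then
\[
|\Delta E|\leq C(|\alpha|+|\beta|)|\alpha\beta| .
\]
If the front of strength $\beta$ is a contact, then $|\Delta E|\leq C\alpha^2|\alpha\beta|$.
\end{lem}

\begin{proof}
The simplified solver does not change $E$, so we consider Lax's solution. The total jump of $s$ is the same before and after the interaction. Hence
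\begin{equation}\label{eq:balance}
|\Delta E|\leq\Bigl|\sum_{\rm incoming}F_k-\sum_{\rm outgoing}F_k\Bigr|,
\end{equation}
where the sums run over acoustic waves, and each $F_k$ is evaluated at the strength and the left state of its wave. By~\eqref{eq:wake}, $F_k$ is $C^2$ in $\sigma$, and
\begin{equation}\label{eq:Fbounds}
|\partial_\sigma^lF_k|\leq C|\sigma|^{3-l}\quad(l=0,1,2),\qquad|\nabla_UF_k|\leq C|\sigma|^3 .
\end{equation}
Let $i$ and $j$ be the families of $\alpha$ and $\beta$, and let $U_L$ be the leftmost state. By~\eqref{eq:Glimm}, the outgoing waves of the other families contribute $O(|\alpha\beta|^3)$ to~\eqref{eq:balance}.

Suppose first that $i\neq j$ and that $i$ is acoustic. The incoming and outgoing $i$-waves differ in strength by $O(|\alpha\beta|)$. Each is separated from $U_L$ only by waves of total strength $O(|\beta|)$. By~\eqref{eq:Fbounds}, their contributions differ by $O(|\alpha|^3|\beta|)$. This proves the second assertion. If $j$ is also acoustic, the $j$-waves add $O(|\beta|^3|\alpha|)$, which gives the first assertion for $i\neq j$.

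Suppose next that $i=j$, with $\alpha$ on the left. The left state of $\beta$ is $U_L+O(|\alpha|)$. The outgoing $i$-wave has left state $U_L+O(|\alpha\beta|)$ and strength $\alpha+\beta+O(|\alpha\beta|)$. Up to an error $O((|\alpha|+|\beta|)^2|\alpha\beta|)$, the right-hand side of~\eqref{eq:balance} is therefore
\[
|F_i(\alpha+\beta,U_L)-F_i(\alpha,U_L)-F_i(\beta,U_L)|
=\Bigl|\int_0^\alpha\!\!\int_0^\beta\partial_\sigma^2F_i(a+b,U_L)\,db\,da\Bigr| .
\]
This is at most $C(|\alpha|+|\beta|)|\alpha\beta|$.
\end{proof}

\subsection{Upper bound for the wake}
The next lemma separates the two kinds of variation. The coefficient $1$ in front of $\TV s(V)$ is essential, since we shall apply the lemma on the order of $\eps^{-3}$ times.

\begin{lem}\label{lem:upper}
There is $C_0\geq1$ with the following property. Let $V-\bar U$ have compact support, with $\TV V\leq\delta_0$, and set $a=\TV f(V)$. Then, for all $t\geq0$,
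\begin{equation}\label{eq:upper}
\TV f(S_tV)\leq C_0a,\qquad \TV s(S_tV)\leq\TV s(V)+C_0a^3 .
\end{equation}
Moreover, the sum $I$ of $|\alpha\beta|$ over all interactions of two physical fronts in $U^h$ satisfies
\begin{equation}\label{eq:I}
I\leq Ca\TV V .
\end{equation}
\end{lem}

\begin{proof}
Applying Lemma~\ref{lem:Riemann} to each initial jump, we get
\begin{equation}\label{eq:initial}
A(0_+)\leq Ca,\qquad E(0_+)\leq\TV s(V)+Ca^3 .
\end{equation}
By (F1), $A+E\leq C\TV V$ at all times.

Two physical fronts are \textit{approaching} if the left one belongs to a faster family, or if they belong to the same acoustic family and one of them is a shock. Let $Q$ be the sum of $|\sigma\sigma'|$ over all approaching pairs. Let $Q_{\rm ac}$ be the same sum over pairs of acoustic fronts. By (F3), the quantities $A$, $E$, $Q$, and $Q_{\rm ac}$ change only when two physical fronts meet. At such a time the colliding pair ceases to be approaching, and~\eqref{eq:Glimm} gives
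\begin{align}
\Delta A&\leq C|\alpha\beta|,\label{eq:dA}\\
\Delta Q&\leq-|\alpha\beta|+C|\alpha\beta|(A+E)\leq-\tfrac12|\alpha\beta|,\label{eq:dQ}\\
\Delta Q_{\rm ac}&\leq-|\alpha\beta|\,\mathbf 1_{\text{both acoustic}}+C|\alpha\beta|A.\label{eq:dQac}
\end{align}
Two contacts never approach, so $Q\leq A(A+E)$. Summing~\eqref{eq:dQ}, we obtain
\[
I\leq2Q(0_+)\leq Ca\TV V,
\]
which is~\eqref{eq:I}. Then~\eqref{eq:initial} and~\eqref{eq:dA} give $A(t)\leq Ca$ for all $t$. In particular, every acoustic front has strength $O(a)$.

Let $I_{\rm ac}$ be the part of $I$ that comes from interactions of two acoustic fronts. Summing~\eqref{eq:dQac}, we find
\[
I_{\rm ac}\leq A(0_+)^2+CaI\leq Ca^2 .
\]
Lemma~\ref{lem:interaction} now yields
\[
E(t)\leq E(0_+)+CaI_{\rm ac}+Ca^2I\leq\TV s(V)+Ca^3 .
\]
Finally, by (F2) and~\eqref{eq:wake},
\[
\TV f(U^h(t))\leq CA(t)+Ch,\qquad \TV s(U^h(t))\leq E(t)+CA(t)^3+Ch .
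\]
We let $h\to0$ and use (F4) and the lower semicontinuity of the variation.
\end{proof}

\subsection{Lower bound for the wake}\label{sec:lower}
We now show that a shock of strength about $\eps$ survives its passage through entropy variations that may be much larger than $\eps$, and that it heats the interval $[0,1]$.

\begin{lem}\label{lem:lower}
For every $M\geq1$ there exist $\delta_1\in(0,\delta_0]$, $\kappa\in(0,1]$, and $c_1>0$ with the following property. Let $\eps>0$ and $y<0$, and set $T_1=2(1-y)/\bar\lambda_n$. Suppose that $V-\bar U$ has compact support and that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\TV V\leq\delta_1$ and $\TV f(V)\leq M\eps$;
\item the jump of $V$ at $y$ is an $n$-shock of strength at most $-3\eps/4$;
\item the variations of $f(V)$ on $(y-2\Lambda T_1,y)$ and on $(y,\infty)$ add up to at most $\kappa\eps$.
\end{enumerate}
Then
\begin{equation}\label{eq:lower}
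\int_0^1s(S_{T_1}V)\,dx\geq\int_0^1s(V)\,dx+2c_1\eps^3 .
\end{equation}
\end{lem}

\begin{proof}
We choose the initial step functions so that they retain the jump at $y$ exactly and satisfy (c). We follow the $n$-front issuing from $y$, continuing it at each interaction as the outgoing $n$-front. Let $\sigma_*(t)$ be its strength. Let $B(t)$ be the sum of $|\sigma|$ over all other $n$-fronts in the region
\[
\Omega=\{(x,t): x>y-2\Lambda T_1+\Lambda t,\ 0<t\leq T_1\}.
\]
The distinguished front moves to the right and so stays in $\Omega$. By (F1), no front enters $\Omega$ through its lateral boundary.

Set $G=-\sigma_*-B$. By (b), (c), and Lemma~\ref{lem:Riemann},
\[
G(0_+)\geq\tfrac34\eps-C\kappa\eps .
\]
We claim that an interaction of two physical fronts lowers $G$ by at most $C|\alpha\beta|$. If the distinguished front absorbs another $n$-front of strength $\beta$, then $-\sigma_*$ decreases by at most $|\beta|+C|\alpha\beta|$, while $B$ decreases by $|\beta|$. In every other case the claim is immediate from~\eqref{eq:Glimm}. Crossings with non-physical fronts and exits from $\Omega$ do not lower $G$. Hence~\eqref{eq:I} and (a) give
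\begin{equation}\label{eq:survive}
-\sigma_*(t)\geq G(t)\geq\bigl(\tfrac34-C\kappa-CM\delta_1\bigr)\eps\geq\frac\eps2\qquad(0<t\leq T_1),
\end{equation}
if $\kappa$ and $\delta_1$ are small enough. Applied successively at the interaction times, this bound also shows that the distinguished front remains a shock, so that it is well defined. For small $h$ its speed is at least $\bar\lambda_n/2$. It therefore crosses the whole of $[0,1]$ before time $T_1$.

For almost every $t$ we have
\[
\frac{d}{dt}\int_0^1s(U^h)\,dx=\sum_{0<x_l(t)<1}\dot x_l\,(s_l^--s_l^+),
\]
where $x_l$ are the positions of the fronts and $s_l^\pm$ are the values of $s$ on their two sides. Contacts contribute nothing, because they are at rest. Rarefaction fronts contribute nothing, because $s_l^-=s_l^+$. Non-physical fronts contribute $O(h)$ in total. An $i$-shock contributes $\dot x_lg_i|\sigma|^3$, which is nonnegative by~\eqref{eq:wake}.

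We discard all shocks except the distinguished one and integrate in time. By~\eqref{eq:survive},
\[
\int_0^1s(U^h(T_1))\,dx-\int_0^1s(U^h(0))\,dx\geq(\inf g_n)\Bigl(\frac\eps2\Bigr)^3-ChT_1 .
\]
Letting $h\to0$ gives~\eqref{eq:lower} with $c_1=(\inf g_n)/16$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}
We first fix the constants. Choose $C_R$ so that $\TV R(\eps\chi)$ and $\TV f(R(\eps\chi))$ are at most $C_R\eps$ for every pulse $\chi$ and all small $\eps$. Set
\[
M=1+C_0C_R,\qquad K=C_0(C_R^3+M^3),
\]
and take $\delta_1,\kappa,c_1$ from Lemma~\ref{lem:lower} for this $M$. By Lemma~\ref{lem:Riemann}, we can choose $\eps_0,\eta>0$ so that $C_R\eps_0\leq\delta_0$ and
\begin{equation}\label{eq:small}
\TV f(V)\leq M\eps_0\ \text{ and }\ \TV s(V)\leq K\eta\quad\Longrightarrow\quad\TV V\leq\delta_1 .
\end{equation}
We shall decrease $\eps_0$ once more, independently of $N$.

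For $m=0,1,\dots,N$, we construct a sum $\varphi_m$ of $m$ smooth pulses with disjoint supports, numbers $\tau_m,\rho_m\geq1$, and an admissible solution $U^m$ on $[0,\tau_m]$ with datum $R(\eps\varphi_m)$. They will satisfy
\begin{gather}
U^m=\bar U\ \text{ for }|x|\geq\rho_m,\qquad|f(U^m)-f(\bar U)|\leq C_0M\eps,\label{eq:P1}\\
\TV f(U^m(\tau_m))\leq\frac{\kappa\eps}{2},\qquad\TV s(U^m(\tau_m))\leq Km\eps^3,\label{eq:P2}\\
\int_0^1\bigl(s(U^m(\tau_m))-\bar s\bigr)\,dx\geq c_1m\eps^3 .\label{eq:P3}
\end{gather}
For $m=0$ we take $U^0=\bar U$ and $\tau_0=\rho_0=1$. Suppose that $U^m$ has been constructed for some $m<N$, and write $\tau=\tau_m$.

\textit{Step 1: adding a distant pulse.}
Set $X=\rho_m+\Lambda\tau+2$. For a pulse $\chi$ supported in $(-\infty,-X+1]$, let
\[
W_\chi(t)=S_tR(\eps\chi).
\]
For $t\leq\tau$ we have $W_\chi=\bar U$ on $x\geq-\rho_m-1$. The supports of $U^m-\bar U$ and $W_\chi-\bar U$ are thus separated, and $U^m+W_\chi-\bar U$ is an admissible solution on $[0,\tau]$. Its datum is $R(\eps(\varphi_m+\chi))$. Denote its value at time $\tau$ by $V_\chi$.

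The datum of $W_\chi$ has constant entropy. Hence Lemma~\ref{lem:upper} and~\eqref{eq:P2} give
\begin{equation}\label{eq:Vchi}
\TV f(V_\chi)\leq M\eps,\qquad\TV s(V_\chi)\leq(Km+C_0C_R^3)\eps^3\leq K\eta .
\end{equation}
By~\eqref{eq:small}, $\TV V_\chi\leq\delta_1$. We can therefore continue the solution for all later times as $S_{t-\tau}V_\chi$. A second application of Lemma~\ref{lem:upper} gives
\begin{equation}\label{eq:after}
\TV f(S_tV_\chi)\leq C_0M\eps,\qquad\TV s(S_tV_\chi)\leq K(m+1)\eps^3\qquad(t\geq0).
\end{equation}
These bounds do not depend on the shape or the length of $\chi$.

\textit{Step 2: the wake of a square pulse.}
Let $\chi_0$ be the indicator function of $[-X',-X]$, where $X'>X+2\Lambda\tau$ is to be chosen. Up to time $\tau$, the solution $W_{\chi_0}$ consists of two separate Riemann fans.

The fan issuing from $-X$ has left state $R(\eps)$ and right state $\bar U$. Since the shock and rarefaction curves have second-order contact,
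\[
\bar U=\Psi_n(-\eps)R(\eps)+O(\eps^3).
\]
This fan thus consists of an $n$-shock of strength $-\eps+O(\eps^3)$ and of other waves of strength $O(\eps^3)$. Let $y$ be the position of this shock at time $\tau$. Then $y<-\rho_m$, and $y$ does not depend on $X'$.

Define $T_1$ as in Lemma~\ref{lem:lower}, and choose $X'$ so large that
\[
-X'+\Lambda\tau<y-2\Lambda T_1 .
\]
At time $\tau$ the fan issuing from $-X'$ then lies to the left of $y-2\Lambda T_1$. The variation in hypothesis (c) of Lemma~\ref{lem:lower} is at most $\kappa\eps/2+C\eps^3$. If $\eps_0$ is small, $V_{\chi_0}$ therefore satisfies (a)--(c). Since $V_{\chi_0}=U^m(\tau)$ on $[0,1]$, we conclude from~\eqref{eq:lower} and~\eqref{eq:P3} that
\begin{equation}\label{eq:square}
\int_0^1\bigl(s(S_{T_1}V_{\chi_0})-\bar s\bigr)\,dx\geq c_1(m+2)\eps^3 .
\end{equation}

\textit{Step 3: smoothing and waiting.}
Let $\chi$ be a mollification of $\chi_0$. It is a smooth pulse supported in $(-\infty,-X+1]$ if the radius of mollification is small. Using~\eqref{eq:Lip} twice, we get
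\[
\|S_{T_1}V_\chi-S_{T_1}V_{\chi_0}\|_{L^1}\leq CL^2\eps\|\chi-\chi_0\|_{L^1}.
\]
We fix the radius so small that~\eqref{eq:square} holds for $\chi$ with $m+1$ in place of $m+2$. As $s_t\geq0$, this lower bound persists for all later times. By~\eqref{eq:decay}, there is $T_2\geq T_1$ such that
\[
\TV f(S_{T_2}V_\chi)\leq\frac{\kappa\eps}{2}.
\]
Set $\varphi_{m+1}=\varphi_m+\chi$ and $\tau_{m+1}=\tau+T_2$, and let $U^{m+1}$ be the solution built in Step~1.

Properties~\eqref{eq:P2} and~\eqref{eq:P3} for $m+1$ follow from~\eqref{eq:after} and the choices just made. The number $\rho_{m+1}$ exists by finite propagation speed. For $t\geq\tau$, the bound on $f$ in~\eqref{eq:P1} follows from~\eqref{eq:after}. For $t\leq\tau$, it follows from the separation of the supports and from $\TV f(W_\chi(t))\leq C_0C_R\eps$. This completes the induction.

Finally, let $\varphi=\varphi_N$ and $T=\tau_N$. By~\eqref{eq:P2} and~\eqref{eq:small}, we can continue $U^N$ beyond $T$ by the semigroup. Then~\eqref{eq:main1} follows from~\eqref{eq:P1}, Lemma~\ref{lem:upper}, and~\eqref{eq:decay}. The lower bound in~\eqref{eq:main2} follows from~\eqref{eq:P3} and $s_t\geq0$. For the upper bound, Lemma~\ref{lem:upper} gives
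\[
\|s(U(t))-\bar s\|_{L^\infty}\leq\TV s(U(t))\leq KN\eps^3+C_0\eps^3\qquad(t\geq T).
\]
The theorem is proved.\qed

\subsection{Proofs of Corollaries~\ref{cor:instability} and~\ref{cor:periodic}}\label{sec:proofcor}
In both proofs, $U$ is the solution of Theorem~\ref{thm:main} with small $\eps$ and $N=\lfloor\eta\eps^{-3}\rfloor$. By~\eqref{eq:main2} and $s_t\geq0$, there is a set $J\subset[0,1]$ of positive measure such that
\begin{equation}\label{eq:hot}
s(U(t))\geq\bar s+\frac{c\eta}{2}\quad\text{a.e. on }J\qquad(t\geq T).
\end{equation}
In particular, $\|U(t)-\bar U\|_{L^\infty}\geq\eta_0$ for $t\geq T$, with $\eta_0>0$ independent of $\eps$. We also note that the dilations $U(x/\ell,t/\ell)$, $\ell>0$, are again admissible solutions.

\begin{proof}[Proof of Corollary~\ref{cor:instability}]
We have $\|U_0-\bar U\|_{L^\infty}\leq C\eps$. Since $0\leq\varphi\leq1$ and $\TV\varphi=2N$,
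\[
|U_0|_q\leq C\eps(2N)^{1/q}\leq C\eps^{1-3/q}.
\]
Both quantities tend to zero with $\eps$, and both are invariant under dilation. Once $\eps$ is fixed, a dilation with large $\ell$ makes the derivatives of $U_0$ of orders $1,\dots,r$ as small as we wish.

For the gas, $f=(-u,p,pu)$, so~\eqref{eq:main1} controls $u$ and $p$. Regard $\theta$ as a function of $(p,s)$. By~\eqref{eq:EOS},
\[
\frac{\partial\theta}{\partial s}=\frac{\det D^2e}{e_{vv}}>0 .
\]
Hence~\eqref{eq:hot} and~\eqref{eq:main1} give the lower bound for the temperature on $\ell J$, after decreasing $\eta_0$ and $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
Choose $\eps$ with $\|U_0-\bar U\|_{L^\infty}\leq\zeta$. Dilate with $\ell$ so small that $\ell T\leq t_*$ and that the perturbation of the datum is supported in $|x|\leq1/8$. For $t\leq T_*$ the dilated solution equals $\bar U$ on $|x|\geq3/8$. Its restriction to $|x|\leq1/2$ therefore extends periodically to an admissible solution with the required properties.
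\end{proof}

\appendix
\section{General lemmas on elementary waves}
For the reader's convenience we prove two classical facts used above. The first is Lax's formula for the entropy production of a weak shock~\cite{Lax71}.

\begin{lem}\label{lem:cubic}
For an acoustic family $i$, formula~\eqref{eq:wake} holds near $(\sigma,U)=(0,\bar U)$ with a smooth function $g_i$, and
\[
g_i(0,U)=-\frac{D^2s(r_i,r_i)}{12\lambda_i}(U).
\]
\end{lem}

\begin{proof}
For $\sigma\geq0$ there is nothing to prove, as $\nabla s\cdot r_i=0$. Let $Y(\sigma)$ be the Hugoniot curve through $U$, and let $\mu(\sigma)$ be the shock speed. Then $Y'(0)=r_i$, $\mu(0)=\lambda_i$, and $\mu'(0)=1/2$. We differentiate $f(Y)-f(U)=\mu(Y-U)$ and multiply by $\nabla s(Y)$. By (H1),
\[
0=\mu\,(s(Y))'+\mu'\,\nabla s(Y)\cdot(Y-U).
\]
It follows that
\begin{align*}
\bigl(\mu\,(s(Y)-s(U))\bigr)'
&=\mu'\bigl(s(Y)-s(U)-\nabla s(Y)\cdot(Y-U)\bigr)\\
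&=-\tfrac14D^2s(r_i,r_i)\sigma^2+O(|\sigma|^3).
\end{align*}
We integrate and divide by $\mu\sigma^3$. The quotient is smooth by Taylor's theorem, and $\lambda_ig_i>0$ because $D^2s$ is negative definite.
\end{proof}

\begin{lem}\label{lem:Riemann}
Let $U^\pm$ be close to $\bar U$, and let $\sigma_1,\dots,\sigma_n$ be the strengths in Lax's solution of the Riemann problem. Write $[f]=f(U^+)-f(U^-)$ and $[s]=s(U^+)-s(U^-)$. Then
\[
\sum_{i\neq i_0}|\sigma_i|\leq C|[f]|,\qquad|\sigma_{i_0}-[s]|\leq C|[f]|^3,\qquad|U^+-U^-|\leq C\bigl(|[f]|+|[s]|\bigr).
\]
\end{lem}

\begin{proof}
The flux does not change across the contact. Across the $i$-th acoustic wave it changes by $\sigma_i(\bar\lambda_ir_i(\bar U)+o(1))$, where $o(1)$ tends to zero with the radius of the ball of states. The vectors $\bar\lambda_ir_i(\bar U)$, $i\neq i_0$, are linearly independent, and this gives the first bound. The second follows from
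\[
[s]=\sigma_{i_0}+\sum_{i\neq i_0}F_i
\]
and~\eqref{eq:wake}. The third follows from the first two, since $|U^+-U^-|\leq C\sum_i|\sigma_i|$.
\end{proof}

\end{document}
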